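\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\Nin}{N_{\mathrm{in}}^\beta}
\DeclareMathOperator{\supp}{supp}

\title{The order of magnitude of the inert nodal domain count for Maa\ss\ forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The random-wave model predicts that an even Hecke--Maa\ss\ cusp form with spectral parameter near $T$ has order $T$ sign changes on a fixed segment of the imaginary axis, and order $T$ inert nodal domains meeting it. We prove this unconditionally, with no loss of $T^\eps$ or of a logarithm, for a proportion of forms arbitrarily close to one in every spectral window of length at least $T^{1/2+\delta}$. In particular, both counts have mean value of exact order $T$. We also show that almost every form changes sign on almost every subsegment of length $A/T$, however slowly $A$ tends to infinity. The main input is a sharp averaged bound for the fourth moment along the segment.
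\end{abstract}

\maketitle

\section{Introduction}

An even Maa\ss\ form is symmetric about the imaginary axis, and its sign changes on that axis therefore produce nodal domains. We determine the order of magnitude of their number on a prescribed compact segment, for a typical form.

Let $X=\mathrm{PSL}_2(\ZZ)\backslash\mathbb H$. By a \emph{form} we mean a real even Hecke--Maa\ss\ cusp form $\phi$, taken up to sign, with Laplace eigenvalue $1/4+t_\phi^2$ and $\int_X\phi^2\,dx\,dy/y^2=1$. We fix $\beta=\{iy:y_0\le y\le y_1\}$ with $1<y_0<y_1$. Let $K_\beta(\phi)$ count the sign changes of $\phi$ along $\beta$, and let $\Nin(\phi)$ count the nodal domains meeting $\beta$. These domains are inert, that is, invariant under $z\mapsto-\bar z$. We put
\[
 \cF=\cF(T,H)=\{\phi:T\le t_\phi\le T+H\},\qquad T^{1/2+\delta}\le H\le T,
\]
where $\delta>0$ is fixed. This family has $\asymp TH$ members.

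\begin{theorem}\label{thm:main}
Fix $\beta$ and $\delta,\eps>0$. For all sufficiently large $T$, uniformly in $H$ and in $\eta>0$,
\begin{equation}\label{eq:main}
 \frac{\#\{\phi\in\cF:\ K_\beta(\phi)\le\eta T\ \text{ or }\ \Nin(\phi)\le\eta T\}}{\#\cF}
 \ll\min\bigl(\eta^{1/2},\,\eta T^\eps\bigr).
\end{equation}
Both counts are $O(T)$ for every $\phi\in\cF$, and
\begin{equation}\label{eq:mean}
 \frac1{\#\cF}\sum_{\phi\in\cF}K_\beta(\phi)\asymp T,\qquad
 \frac1{\#\cF}\sum_{\phi\in\cF}\Nin(\phi)\asymp T.
\end{equation}
\end{theorem}

Thus $99\%$ of the forms have both counts between two fixed positive multiples of $T$. This is the order predicted by the random-wave model \cite{GRS}. If $A\to\infty$ arbitrarily slowly, all but $o(\#\cF)$ forms have both counts at least $T/A$.

The sign changes also fill the segment down to the scale of the wavelength. Let $\cG_A(\phi)$ be the set of $s\in[\log y_0,\log y_1]$ such that $s'\mapsto\phi(ie^{s'})$ has no sign change for $|s'-s|<A/T$.

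\begin{theorem}\label{thm:gaps}
For every $A\ge1$ and all $T$ sufficiently large in terms of $A$, $\beta$ and $\delta$,
\[
 \frac1{\#\cF}\sum_{\phi\in\cF}|\cG_A(\phi)|\ll_{\beta,\delta}A^{-1/8}.
\]
Consequently, if $A\to\infty$ with $T$, then $|\cG_A(\phi)|=o(1)$ for all but $o(\#\cF)$ forms.
\end{theorem}

Since each form has $O(T)$ zeros on $\beta$, the scale $1/T$ cannot be reduced.

Ghosh, Reznikov and Sarnak \cite{GRS} obtained $T^{1/12-\eps}$ inert domains on long fixed segments under the Lindel\"of hypothesis. Jung \cite{Jung} proved the bound $T^{1/8-\eps}$ on every fixed segment for almost all forms, in windows of length $T^{1/3}$. Jang and Jung \cite{JJ} showed how quantum unique ergodicity forces such counts to tend to infinity. Zenz \cite{Zenz} proved the bound $T^{1/6-\eps}$ for every form. The bound $T^{1-\eps}$ was obtained conditionally by Ki \cite{Ki}, by Kelmer, Kontorovich and Lutsko \cite{KKL}, and by Zenz \cite[Cor.~3.2]{Zenz}. All three assume an $L^p$ bound on $\beta$ for some $p>2$, and Zenz assumes nothing else.

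Our main analytic result is the case $p=4$ of that hypothesis on average, in sharp form. We put $u_\phi(s)=\phi(ie^s)$ and $I=[\log y_0,\log y_1]$. We fix $\psi\in C_c^\infty((0,\infty))$ with $0\le\psi\le1$ and $\psi=1$ on a neighborhood of $I$, and define
\[
 f_\phi=\psi u_\phi,\qquad M(\phi)=\int_\RR f_\phi(s)^4\,ds,\qquad
 D_B(\phi)=\int_{B\le|\xi|\le T/B}\bigl|\widehat{f_\phi^2}(\xi)\bigr|^2\,d\xi .
\]
We abbreviate $L_\phi=L(1,\operatorname{sym}^2\phi)$.

\begin{theorem}\label{thm:moment}
For all sufficiently large $T$,
\begin{equation}\label{eq:moment}
 \sum_{\phi\in\cF}L_\phi M(\phi)\ll_{\psi,\delta}TH.
\end{equation}
Moreover, for every $B\ge1$ and all $T$ sufficiently large in terms of $B$, $\psi$ and $\delta$,
\begin{equation}\label{eq:variance}
 \sum_{\phi\in\cF}L_\phi D_B(\phi)\ll_{\psi,\delta}B^{-1/2}TH.
\end{equation}
\end{theorem}

The first estimate and Zenz's counting inequality give Theorem~\ref{thm:main}. The second shows that $\phi^2$ fluctuates little along $\beta$ at scales between the wavelength and the macroscopic scale. It leads to Theorem~\ref{thm:gaps}.

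One expects $K_\beta(\phi)\gg t_\phi$ for every form, and we do not prove this. For the exceptional forms in \eqref{eq:main} we add nothing to Zenz's bound. We also do not obtain a single constant $\eta$ for which the exceptional proportion tends to zero. That would follow from concentration of $M(\phi)$, which is an eighth-moment problem.

\subsection*{Notation and normalization}
We write $\widehat f(\xi)=\int f(s)e^{-i\xi s}\,ds$, and a dot denotes $d/ds$. Implied constants may depend on $\beta$, $\psi$, $\delta$, $\eps$ and on an arbitrary exponent $N$. They depend on $B$ only where indicated. We have
\begin{equation}\label{eq:fourier}
 \phi(x+iy)=\rho_\phi\sqrt y\sum_{n\ne0}\lambda_\phi(|n|)K_{it_\phi}(2\pi|n|y)e^{2\pi inx},
 \qquad \rho_\phi^2=\frac{2\cosh(\pi t_\phi)}{L_\phi},
\end{equation}
with $\lambda_\phi(n)\ll n$. The number of forms with $t_\phi\le T$ is $T^2/24+O(T\log T)$ \cite{Ven}. Hoffstein and Lockhart \cite{HL} proved $L_\phi\gg t_\phi^{-\eps}$. Kuznetsov \cite{Kuz} showed that the sum of $L_\phi^{-1}$ over the even and odd Hecke--Maa\ss\ cusp forms with $t_\phi\le T$ is $cT^2+O(T\log T)$ for a constant $c$. Hence
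\begin{equation}\label{eq:harmonic}
 \sum_{\phi\in\cF}L_\phi^{-1}\ll TH.
\end{equation}

\section{Outline}

The pre-trace formula expresses a spectral sum of $\lambda_\phi(n)\phi(z)^2$ as a sum over integer matrices of determinant $n$. These spectral sums are essentially the Fourier coefficients of one cusp form, a linear combination of the $\phi$ with coefficients $\phi(z)^2$. Its squared norm is a fourth moment. Parseval's formula therefore bounds that moment by a sum over pairs $\gamma,\gamma'$ with equal determinant and entries $O(\sqrt T)$. We make this reduction in Section~\ref{sec:reduction}.

There are about $T^2$ diagonal pairs, and they contribute the expected order $TH$. There are about $T^3$ other pairs, with phase $t(r_\gamma-r_{\gamma'})$, where $r_\gamma$ is the distance from $z$ to $\gamma z$. The spectral integral restricts us to $r_\gamma-r_{\gamma'}\ll1/H$. The integral along $\beta$ restricts us to $\dot r_\gamma-\dot r_{\gamma'}\ll T^{-1/2}$. In Section~\ref{sec:counting} we show that the surviving pairs are fewer than the diagonal ones by a power of $T$, as soon as $H\ge T^{1/2+\delta}$. This saving absorbs all divisor functions, so no logarithm remains.

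A matrix $\gamma$ oscillates along $\beta$ with frequency $t\dot r_\gamma$. Only a small proportion of matrices have $\dot r_\gamma\ll1/B$, which gives \eqref{eq:variance}. We assemble the estimates in Section~\ref{sec:completion}.

\subsection*{Comparison with earlier methods}
The idea of bounding a fourth moment by counting pairs of matrices of equal determinant is due to Khayutin, Nelson and Steiner \cite{KS,KNS}, who use the theta correspondence. Steiner \cite{Ste} reduced the pointwise problem in the eigenvalue aspect to such a count. Assing and Humphries \cite{AH} proved the bound $T^{2+\eps}$ in dyadic windows at Heegner points, using Waldspurger's formula. We use the pre-trace formula in place of theta functions, and we keep the oscillation of the kernel so that integration along $\beta$ can act on it. For a fixed test function on $\beta$, the spectral variance of $\phi^2$ was bounded by Sun and Zhang \cite{SZ}. Here we need all frequencies up to $T$. The comparison of $\int|u|$ with $|\int u|$ on short intervals, used for Theorem~\ref{thm:gaps}, is classical \cite{Lit}.

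\section{From the fourth moment to nodal domains}

We use two results of Zenz, valid for all forms as $t_\phi\to\infty$. The first is \cite[Cor.~3.2]{Zenz} with $p=4$:
\begin{equation}\label{eq:Z1}
 K_\beta(\phi)\gg t_\phi\Bigl(\int_Iu_\phi^4\,ds\Bigr)^{-1}.
\end{equation}
The second is \cite[Prop.~6.2]{Zenz}. For fixed $\psi_0\in C_c^\infty((0,\infty))$ with $0\le\psi_0\le1$, and fixed real even $F\in C_c^\infty((-1,1))$,
\begin{equation}\label{eq:Z2}
 \frac1{2\pi}\int_\RR F(\xi/t_\phi)\,|\widehat{\psi_0u_\phi}(\xi)|^2\,d\xi
 \longrightarrow\frac6{\pi^2}\int\psi_0^2\,ds\int_{-1}^1\frac{F(\tau)\,d\tau}{\sqrt{1-\tau^2}}.
\end{equation}
Letting $F$ increase to $1$, and noting that $6/\pi>1$, we find that each fixed compact interval $J\subset(0,\infty)$ satisfies
\begin{equation}\label{eq:mass}
 \int_Ju_\phi^2\,ds\ge|J|\qquad\text{for all sufficiently large }t_\phi.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
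Let $Z$ be the number of zeros of $\phi$ on $\beta$. The topological inequality of \cite[\S\S1--2]{GRS} states that
\[
 1+\tfrac12K_\beta(\phi)\le\Nin(\phi)\le1+Z.
\]
Let $\mathcal B$ be the set counted in \eqref{eq:main}. Its members have $K_\beta(\phi)\le2\eta T$, and hence $M(\phi)\gg1/\eta$ by \eqref{eq:Z1}. Thus \eqref{eq:moment} gives $\sum_{\mathcal B}L_\phi\ll\eta TH$. The lower bound for $L_\phi$ yields $\#\mathcal B\ll\eta T^{1+\eps}H$. Cauchy--Schwarz and \eqref{eq:harmonic} yield
\[
 (\#\mathcal B)^2\le\sum_{\mathcal B}L_\phi\sum_{\cF}L_\phi^{-1}\ll\eta(TH)^2.
\]
This proves \eqref{eq:main}. For a small fixed $\eta$ at most half of the forms are exceptional, which gives the lower bounds in \eqref{eq:mean}.

The bound $Z\ll T$ is the complexification argument of Toth and Zelditch \cite{TZ}, which we recall. Since $|K_{it}(w)|\le K_0(\Re w)$, the expansion \eqref{eq:fourier} continues $u_\phi$ holomorphically to $|\Im s|<\pi/2$, with $|u_\phi|\le e^{O(T)}$ on compact subsets. By \eqref{eq:mass}, $\max_J|u_\phi|\ge1$ on each of finitely many short intervals $J$ covering $I$. Jensen's formula at the points of maximum gives $Z\ll T$.
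\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gaps}]
We may assume that $A\ge16$ and that $\psi=1$ within distance $2/A$ of $I$. We put $B=\sqrt A$ and $m_\ell=(2\ell)^{-1}\mathbf 1_{[-\ell,\ell]}$, so that $\widehat m_\ell(\xi)=\sin(\ell\xi)/(\ell\xi)$. We drop $\phi$ from the notation, write $\cG=\cG_A(\phi)$, and set $g=\mathbf 1_\cG*m_{A/T}$. Then $0\le g\le1$ and $\int g=|\cG|$. We estimate $\int gf^2$ in two ways, taking $T$ large in terms of $A$.

By \eqref{eq:Z2}, $\int_{|\xi|\le T/B}|\widehat f|^2\ll1/B$. For $|\xi|>T/B$ we have $|\widehat m_{A/T}(\xi)|\le1/B$. Since $\|f\|_2^2\ll M^{1/2}$, it follows that $\|f*m_{A/T}\|_2^2\ll B^{-1}(1+M)^{1/2}$. On $\cG$ we have $|f|*m_{A/T}=|f*m_{A/T}|$. Hence $\int g|f|\ll\|f*m_{A/T}\|_2$, and H\"older's inequality gives
\begin{equation}\label{eq:small}
 \int gf^2\le\Bigl(\int g|f|\Bigr)^{2/3}M^{1/3}\ll B^{-1/3}(1+M)^{1/2}.
\end{equation}

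Every interval of length $2/A$ contains an interval $[j/A,(j+1)/A]$. We apply \eqref{eq:mass} to the finitely many of these near $I$, and find that $f^2*m_{1/A}\ge1/2$ on $\supp g$. Therefore
\[
 \int gf^2\ge\frac{|\cG|}2-\frac1{2\pi}\int_\RR
 \bigl|\widehat{\mathbf 1_\cG}\bigr|\,\bigl|\widehat{f^2}\bigr|\,
 \bigl|\widehat m_{A/T}\,(1-\widehat m_{1/A})\bigr|\,d\xi .
\]
The last factor is bounded, and it is $O(1/B)$ when $|\xi|<B$ or $|\xi|>T/B$. By Cauchy--Schwarz, the integral is $O(D_B^{1/2}+M^{1/2}/B)$. Comparing with \eqref{eq:small}, we obtain
\[
 |\cG|\ll D_B^{1/2}+B^{-1/3}(1+M^{1/2}).
\]
We sum over $\cF$ using Cauchy--Schwarz, \eqref{eq:harmonic} and Theorem~\ref{thm:moment}. The result is $O(B^{-1/4}TH)$, as required. The last assertion follows because $\cG_A(\phi)$ decreases with $A$.
\end{proof}

\section{Reduction to a sum over matrices}\label{sec:reduction}

It remains to prove Theorem~\ref{thm:moment}. After decreasing $\delta$ and covering a long window by short ones, we may assume from now on that
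\[
 0<\delta\le1/8,\qquad H=T^{1/2+\delta}.
\]
We first recover a spectral mean square from sums twisted by Hecke eigenvalues. For $1\le n\le8T$, we define $R_n\ge0$ by $\cosh R_n=8T/n$.

\begin{lemma}\label{lem:dual}
Let $c_\phi$ be complex numbers indexed by the forms with $T/2\le t_\phi\le2T$, and put $G_n(r)=\sum_\phi c_\phi\lambda_\phi(n)\cos(t_\phi r)$. For large $T$,
\[
 \sum_\phi L_\phi|c_\phi|^2\ll\frac1T\sum_{n\le8T}\int_0^{R_n}|G_n(r)|^2\,dr.
\]
\end{lemma}

\begin{proof}
Let $\Theta=\sum c_\phi\cosh(\pi t_\phi/2)\rho_\phi^{-1}\phi$. By \eqref{eq:fourier}, $\|\Theta\|_2^2\ge\frac14\sum L_\phi|c_\phi|^2$. The strip $|x|\le1/2$, $y\ge1/(2\pi)$ contains a fundamental domain. Parseval's formula in $x$ therefore gives
\[
 \|\Theta\|_2^2\le2\sum_{n\ge1}\int_n^\infty|a_n(v)|^2\,\frac{dv}v,\qquad
 a_n(v)=\sum_\phi c_\phi\lambda_\phi(n)\cosh(\pi t_\phi/2)K_{it_\phi}(v).
\]
For $v\ge8T$ we have $a_n(v)\ll ne^{-v/2}\sum|c_\phi|$, so this range contributes $O(T^{-N}(\sum|c_\phi|)^2)$. We cover the remaining range by intervals $[Y,2Y]$ with $Y=2^jn\le8T$, and use \cite[10.32.7]{DLMF}:
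\[
 \cosh(\pi t/2)K_{it}(v)=\frac12\int_\RR\cos(v\sinh r)\cos(tr)\,dr.
\]
We fix a smooth $\chi_0$ supported in $[1/16,8]$ and equal to one on $[1/8,4]$, and put $\chi_Y(r)=\chi_0(Y\cosh r/T)$. On the support of $1-\chi_Y$, the phases $v\sinh r\pm tr$ have first derivative $\gg T+Y\cosh r$ in absolute value. Their higher derivatives are $O(Y\cosh r)$, and all derivatives of $\chi_Y$ are bounded. Repeated integration by parts gives
\[
 a_n(v)=\int_0^\infty\chi_Y(r)G_n(r)\cos(v\sinh r)\,dr+O\Bigl(T^{-N}\sum|c_\phi|\Bigr).
\]
By Plancherel's theorem in the variable $\sinh r$, the first term contributes to $\int_Y^{2Y}|a_n|^2\,dv/v$ an amount
\[
 \ll\frac1Y\int_0^\infty\frac{|\chi_YG_n|^2}{\cosh r}\,dr\ll\frac1T\int_0^\infty|\chi_YG_n|^2\,dr.
\]
The supports of the $\chi_Y$ have bounded overlap and lie in $|r|\le R_n$. Finally, $(\sum|c_\phi|)^2\ll T^2\sum L_\phi|c_\phi|^2$, so the errors can be absorbed into the left side.
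\end{proof}

We fix an even Schwartz function $h_0\ge0$ with $\supp\widehat{h_0}\subset[-1,1]$ and $h_0\ge1$ on $[-1,1]$. We put
\[
 h(t)=h_0\Bigl(\frac{t-T}H\Bigr)+h_0\Bigl(\frac{t+T}H\Bigr),\qquad W(t)=h(t)^2w(t/T),
\]
where $w\ge0$ is smooth, supported in $[1/3,3]$ and equal to one on $[1/2,2]$. Then $h(t)\ll(T+|t|)^{-N}$ for $t=i/2$ and for real $t$ with $|t|\notin[T/2,2T]$. Also $\int W\ll H$, and integration by parts gives
\begin{equation}\label{eq:W}
 \int_0^\infty W(t)e^{it\Delta}\,\frac{dt}t\ll\frac HT(1+H|\Delta|)^{-N}\qquad(\Delta\in\RR).
\end{equation}

Let $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ be an integer matrix of determinant $n\ge1$. We write $|\gamma|$ for the largest absolute value of an entry, and $r_\gamma(s)$ for the hyperbolic distance from $ie^s$ to $\gamma(ie^s)$. Then
\begin{equation}\label{eq:distance}
 2n\cosh r_\gamma(s)=a^2+d^2+b^2e^{-2s}+c^2e^{2s}.
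\end{equation}
We may thus choose a power of two $U_0\asymp\sqrt T$ such that $|\gamma|<U_0$ whenever $n\le8T$, $s\in\supp\psi$ and $r_\gamma(s)\le R_n+1$. With the spherical function $\Phi_t(r)=P_{-1/2+it}(\cosh r)$, we define
\[
 S_n(t,s)=\frac1{\sqrt n}\sum_{\det\gamma=n,\ |\gamma|<U_0}\Phi_t(r_\gamma(s)).
\]
For measurable $\Xi\subset\RR$, we measure the family $S=(S_n)$ and its pieces by the seminorm
\[
 \|S\|_\Xi^2=\frac1H\int_0^\infty W(t)\sum_{n\le8T}\int_\Xi
 \Bigl|\int_\RR\psi(s)^2S_n(t,s)e^{-i\xi s}\,ds\Bigr|^2d\xi\,dt.
\]
By Plancherel's theorem,
\begin{equation}\label{eq:plancherel}
 \|S\|_\Xi^2\le\frac{2\pi}H\iint W(t)\psi(s)^4\sum_{n\le8T}|S_n(t,s)|^2\,ds\,dt.
\end{equation}

\begin{proposition}\label{prop:reduction}
Uniformly in $\Xi$,
\[
 \sum_{\phi\in\cF}L_\phi\int_\Xi\bigl|\widehat{f_\phi^2}(\xi)\bigr|^2\,d\xi\ll TH\bigl(\|S\|_\Xi^2+T^{-1/4}\bigr).
\]
\end{proposition}

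\begin{proof}
Let $n\le8T$, $0\le r\le R_n$ and $s\in\supp\psi$. We apply the $n$th Hecke operator to the pre-trace formula with spectral weight $h(t)\cos(tr)$, as in \cite{IS}. The associated point-pair invariant is
\[
 k(\varrho)=\frac1{2\pi}\int_0^\infty h(t)\cos(tr)\Phi_t(\varrho)\,t\tanh(\pi t)\,dt.
\]
It vanishes for $\varrho>r+1$, because the Fourier transform of the weight is supported in $[-r-1,r+1]$. Hence only matrices with $|\gamma|<U_0$ occur. Odd cusp forms vanish on the imaginary axis, while the constant function and the forms with $t_\phi\notin[T/2,2T]$ contribute $O(T^{-N})$. We obtain
\begin{multline}\label{eq:pretrace}
 \sum_{T/2\le t_\phi\le2T}h(t_\phi)\lambda_\phi(n)\cos(t_\phi r)u_\phi(s)^2\\
 =\frac1{4\pi}\int_0^\infty h(t)\Bigl(t\tanh(\pi t)S_n(t,s)-2\tau_t(n)|E(ie^s,\tfrac12+it)|^2\Bigr)\cos(tr)\,dt+O(T^{-N}),
\end{multline}
where $E$ is the Eisenstein series and $\tau_t(n)=\sum_{ad=n}(a/d)^{it}$.

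We multiply by $\psi^2$ and take the Fourier transform in $s$. The left side becomes the function $G_n(r)$ of Lemma~\ref{lem:dual}, with $c_\phi=h(t_\phi)\widehat{f_\phi^2}(\xi)$. We apply that lemma and integrate over $\xi\in\Xi$. The error in \eqref{eq:pretrace} is negligible by Plancherel's theorem in $s$. In the other terms we extend the $r$-integral to $(0,\infty)$ and use Plancherel's theorem for the cosine transform.

The term containing $S_n$ gives $O(TH\|S\|_\Xi^2+T^{-N})$. The Eisenstein term gives
\[
 \ll T^\eps\iint h(t)^2\psi(s)^4|E(ie^s,\tfrac12+it)|^4\,ds\,dt.
\]
On $\supp\psi$ we have $E(ie^s,\frac12+it)\ll(1+|t|)^{1/3+\eps}$ by Blomer \cite[Thm.~1]{Blo}; see the proof of \cite[Cor.~3.3]{Zenz}. We also have $\int\psi^2|E(ie^s,\frac12+it)|^2\,ds\ll\log(2+|t|)$ by \cite[Thm.~3.2]{JY} with zero shift. The Eisenstein term is therefore $O(HT^{3/4})$.
\end{proof}

\section{Counting pairs of matrices}\label{sec:counting}

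We write $F\lesssim G$ for $F\ll T^{C\eps}G$ with an absolute constant $C$. Throughout, $s\in\supp\psi$. To a matrix $\gamma$ of determinant $n$ we attach
\[
 p=a+d,\quad q=a-d,\quad v_\pm=ce^s\pm be^{-s},\quad
 P=\sqrt{p^2+v_-^2},\quad Q=\sqrt{q^2+v_+^2}.
\]
Primed letters refer to a second matrix $\gamma'$. From \eqref{eq:distance} and $\dot v_\pm=v_\mp$ we obtain
\begin{equation}\label{eq:PQ}
\begin{gathered}
 P^2=2n(\cosh r_\gamma+1),\qquad Q^2=2n(\cosh r_\gamma-1),\\
 PQ=2n\sinh r_\gamma,\qquad PQ\,\dot r_\gamma=2v_+v_-.
\end{gathered}
\end{equation}
In particular $Q\le P\asymp|\gamma|$, and $|\dot r_\gamma|\le2$ where $Q\ne0$.

For $1\le V\ll U\ll\sqrt T$, let $\cC=\cC(U,V;s)$ be the set of nonscalar matrices of positive determinant with $U\le|\gamma|<2U$ and $Q\le2V$. In this set $p,v_-\ll U$ and $q,v_+\ll V$. The linear map $(b,c)\mapsto(v_+,v_-)$ and its inverse are bounded. Hence a rectangle with sides $X_1,X_2$ contains $O((1+X_1)(1+X_2))$ of the points $(v_+,v_-)$. In particular, there are $O(UV)$ choices for $(b,c)$, as there are for $(p,q)$. For each $n\ge1$,
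\begin{equation}\label{eq:single}
 \#\{\gamma\in\cC:\det\gamma=n\}\lesssim UV.
\end{equation}
Indeed, given $(b,c)$ with $n+bc\ne0$, the divisor bound applies to $ad=n+bc$. If $bc=-n$, there are $\lesssim1$ choices for $(b,c)$ and $O(U)$ choices for $(a,d)$.

We call two matrices \emph{equivalent} if they have the same values of $p^2,q^2,b^2,c^2$. Each class has at most $16$ members.

\begin{lemma}\label{lem:pairs}
For each $s$, the number of inequivalent pairs $\gamma,\gamma'\in\cC$ of equal determinant such that
\begin{equation}\label{eq:conditions}
 |Q^2-Q'^2|\lesssim UV/H,\qquad |v_+v_--v_+'v_-'|\lesssim U
\end{equation}
is $\lesssim UV\,T^{1-\delta}$.
\end{lemma}

\begin{proof}
We first show that, given $(b,c)$, there are $\lesssim U$ choices for $(b',c')$. If $v_+'\in[j,j+1]$ with $j\in\ZZ$, then $v_+'v_-'=jv_-'+O(U)$. Thus \eqref{eq:conditions} confines $v_-'$ to an interval of length $\lesssim U/(1+|j|)$. Summing over $j\ll V$ proves the claim.

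We put $m_1=p^2-p'^2$ and $m_2=q^2-q'^2$. Equality of the determinants gives
\begin{equation}\label{eq:m}
 m_1-m_2=4(bc-b'c'),\qquad
 m_1+v_-^2-v_-'^2=m_2+v_+^2-v_+'^2=Q^2-Q'^2.
\end{equation}
We note that $UV/H\ll U$, and distinguish three cases.

Suppose that $m_1m_2\ne0$. There are $\lesssim U^2V$ choices for $(b,c,b',c')$. By \eqref{eq:conditions} and \eqref{eq:m}, each allows $\lesssim1+UV/H$ pairs $(m_1,m_2)$. The divisor bound then leaves $\lesssim1$ choices for $(p,q,p',q')$. The total is
\[
 \lesssim UV\bigl(U+U^2V/H\bigr)\ll UV\,T^{1-\delta}.
\]

Suppose that exactly one of $m_1,m_2$ vanishes. The other is then determined by $(b,c,b',c')$. So there are $\lesssim U$ choices for $(p,q,p',q')$ if $m_1=0$, and $\lesssim V$ choices if $m_2=0$. We let $(v,\tilde v)$ be $(v_-,v_+)$ in the first case and $(v_+,v_-)$ in the second. By \eqref{eq:m}, $|v^2-v'^2|\lesssim U$.

If $|v|\ge U^{3/4}$, then $|v'-\sigma v|\lesssim U^{1/4}$ for some sign $\sigma$. The second condition in \eqref{eq:conditions} gives $|v(\tilde v-\sigma\tilde v')|\lesssim U^{5/4}$, and hence $|\tilde v'-\sigma\tilde v|\lesssim U^{1/2}$. This leaves $\lesssim U^{3/4}$ choices for $(b',c')$, and $\lesssim U^{11/4}V$ pairs in all.

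If $|v|<U^{3/4}$, there are $O(U^{3/4}V)$ choices for $(b,c)$ when $m_1=0$, and $O(U^{7/4})$ when $m_2=0$. With $\lesssim U$ choices for $(b',c')$, we again find $\lesssim U^{11/4}V$ pairs. This is acceptable, since $U^{7/4}\ll T^{7/8}\le T^{1-\delta}$.

Suppose finally that $m_1=m_2=0$. There are $O(UV)$ choices for $(p,q,p',q')$, and $bc=b'c'$. We put $m_3=b^2-b'^2$ and $m_4=c^2-c'^2$. These are not both zero, because the pair is inequivalent. Equations \eqref{eq:conditions} and \eqref{eq:m} give $|m_4e^{2s}\pm m_3e^{-2s}|\lesssim U$ for both signs, so $|m_3|,|m_4|\lesssim U$. Moreover,
\[
 m_3m_4=(bc-b'c')^2-(bc'-b'c)^2=-(bc'-b'c)^2.
\]
If $m_3m_4\ne0$, we choose $bc'-b'c$ in $\lesssim U$ ways. The divisor bound leaves $\lesssim1$ choices for $(m_3,m_4)$, and then for $(b,c,b',c')$. If $m_3=0\ne m_4$, then $bc=b'c'$ forces $b=b'=0$, and there are $\lesssim U$ choices for $(c,c')$. The case $m_4=0$ is symmetric. The total is $\lesssim U^2V$.
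\end{proof}

\section{Completion of the moment estimate}\label{sec:completion}

We treat both parts of Theorem~\ref{thm:moment} together. Either $\Xi=\RR$ and $B=1$, or $B\ge1$ is fixed and $\Xi=\{\xi:B\le|\xi|\le T/B\}$.

For $t\ge1$ and $t\tanh r\ge1$ we have the standard approximation
\[
 \Phi_t(r)=\Bigl(\frac2{\pi t\sinh r}\Bigr)^{1/2}\Bigl(\cos(tr-\pi/4)+O\Bigl(\frac1{t\tanh r}\Bigr)\Bigr).
\]
To see that it is uniform, note that $y(r)=\sqrt{\sinh r}\,\Phi_t(r)$ solves $y''+t^2y=-y/(4\sinh^2r)$. As $r\to\infty$, we have $y(r)=\sqrt{2/\pi}\,\Re\bigl(e^{itr}\Gamma(it)/\Gamma(\frac12+it)\bigr)+o(1)$. Variation of constants from infinity, Gronwall's inequality and Stirling's formula give the stated error. Together with $|\Phi_t|\le1$ and \eqref{eq:PQ}, this shows that, for $t\asymp T$ and $|\gamma|<U_0$,
\begin{align}
 n^{-1}\Phi_t(r_\gamma)^2&\ll(1+TPQ)^{-1},\label{eq:size}\\
 n^{-1/2}\Phi_t(r_\gamma)&=\frac2{\sqrt{\pi tPQ}}\Bigl(\cos(tr_\gamma-\pi/4)+O\Bigl(\frac P{TQ}\Bigr)\Bigr)\qquad(Q\ge1).\label{eq:osc}
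\end{align}

We choose a smooth partition of unity $1=\sum_V\omega_V$ on $[0,\infty)$, with $V=1,2,4,\dots$. Here $\omega_1$ is supported in $[0,2]$, and for $V\ge2$ we have $\omega_V(x)=\omega(x/V)$ with $\omega$ supported in $[1/2,2]$. We write
\begin{equation}\label{eq:decomposition}
 S=S^0+\sum_{U,V}S^{U,V}.
\end{equation}
The scalar matrices form $S^0$. The piece $S^{U,V}$ consists of the nonscalar matrices with $U\le|\gamma|<2U$, weighted by $\omega_V(Q)$. Both $U$ and $V$ are powers of two, and $V\ll U<U_0$.

We begin with the matrices that nearly fix the point $ie^s$.

\begin{lemma}\label{lem:near}
We have $\|S^{U,1}\|_\Xi^2\lesssim T^{-1/2}$.
\end{lemma}

\begin{proof}
Let $\cC=\cC(U,1;s)$. By Cauchy--Schwarz and \eqref{eq:size},
\[
 \sum_n|S_n^{U,1}(t,s)|^2\ll\sum_{\substack{\gamma,\gamma'\in\cC\\ \det\gamma=\det\gamma'}}\frac1{1+TUQ}.
\]
The summand depends only on $s$ and $(q,b,c)$. Given these, there are $O(U)$ choices for $(q',b',c')$, and
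\[
 p^2-p'^2=q^2-q'^2+4(bc-b'c').
\]
If the right side is nonzero, there are $\lesssim1$ solutions $(p,p')$. If it is zero, there are $O(U)$ solutions, but this happens for only $\lesssim1$ triples $(q',b',c')$. Indeed, $q'=O(1)$ then determines $b'c'$, and if $b'c'=0$ the bound $|v_+'|\le2$ forces $b',c'=O(1)$. Hence each $(q,b,c)$ occurs $\lesssim U$ times.

Let $m=\max(|b|,|c|)$. If $m\ge1$, the set of $s\in\supp\psi$ with $|v_+|\le x$ has measure $O(x/m)$ for every $x>0$. This is because either $|ce^{2s}+b|\gg m$ throughout $\supp\psi$, or $|c|\gg m$. Since $Q\ge|v_+|$, we obtain
\[
 \int\frac{\psi(s)^4\,ds}{1+TUQ}\ll\frac{\log T}{TUm}.
\]
If $m=0$, then $q\ne0$ and the integral is $O(1/(TU))$. The sum of these integrals over $|q|\le2$ and $|b|,|c|<2U$ is $\lesssim1/T$. By \eqref{eq:plancherel}, $\|S^{U,1}\|_\Xi^2\lesssim U/T$.
\end{proof}

For the other pieces we use the following form of integration by parts. Suppose that $g$ is supported in a fixed interval and that $g^{(j)}\ll_jY^j$ for $j\ge0$. Suppose also that on its support the real phase $\varphi$ satisfies $|\dot\varphi|\ge R$ and $\varphi^{(j+1)}\ll_jRY^j$ for $j\ge1$. Then
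\begin{equation}\label{eq:parts}
 \int g(s)e^{i\varphi(s)}\,ds\ll_N(Y/R)^N.
\end{equation}

\begin{proposition}\label{prop:far}
For $V\ge2$,
\[
 \|S^{U,V}\|_\Xi^2\ll B^{-1/2}\,\frac{UV}T+O_B(T^{-\delta/2}).
\]
\end{proposition}

\begin{proof}
Here $P\asymp U$, $Q\asymp V$ and $n\ll U^2$. By \eqref{eq:plancherel} and \eqref{eq:single}, the error term in \eqref{eq:osc} contributes
\[
 \lesssim U^2\cdot(UV)^2\cdot\frac1{TUV}\Bigl(\frac U{TV}\Bigr)^2\ll T^{-1/2}.
\]
We write the cosine as a sum of two exponentials. They are complex conjugates and $\Xi=-\Xi$, so it suffices to treat $e^{itr_\gamma}$.

We put $\kappa=U/V$, so that $1\ll\kappa\ll\sqrt T$. All derivatives of $v_\pm$ are $O(U)$, and $\dot r_\gamma=2(v_+/Q)(v_-/P)$. Where $Q\asymp V$, the chain rule therefore shows that the $j$th derivatives of $P/U$, $Q/V$ and $\dot r_\gamma$ are $O_j(\kappa^j)$.

We fix a smooth $\chi$ with $0\le\chi\le1$, equal to one on $[-6,6]$ and supported in $[-7,7]$. We may insert the factor $\chi(B\dot r_\gamma)$ in each term. When $B=1$, this factor equals one. Otherwise, on the support of $1-\chi(B\dot r_\gamma)$ we have $|t\dot r_\gamma-\xi|\ge T/B$ for $t\in\supp W$ and $\xi\in\Xi$. Then \eqref{eq:parts}, with $R=T/B$ and $Y=B\kappa$, shows that the omitted part is $O_B(T^{-N})$.

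We now apply \eqref{eq:plancherel} and open the square. It remains to bound
\begin{equation}\label{eq:opened}
 \frac1H\sum_{\det\gamma=\det\gamma'}\iint W(t)\,g_\gamma(s)g_{\gamma'}(s)\,e^{it\Delta(s)}\,ds\,\frac{dt}t,
\end{equation}
where $\gamma,\gamma'$ run over the matrices in $S^{U,V}$ and
\[
 \Delta=r_\gamma-r_{\gamma'},\qquad
 g_\gamma=\frac{\psi^2\,\omega(Q/V)\,\chi(B\dot r_\gamma)}{\sqrt{PQ}}.
\]
We have $g_\gamma\ll(UV)^{-1/2}$ and $g_\gamma^{(j)}\ll_{j,B}(UV)^{-1/2}\kappa^j$.

The equivalent pairs contribute $\ll T^{-1}\int\sum_\gamma g_\gamma(s)^2\,ds$. If $g_\gamma(s)\ne0$, then $v_+v_-\ll UV/B$ by \eqref{eq:PQ}. Hence $v_+\ll VB^{-1/2}$ or $v_-\ll UB^{-1/2}$. This leaves $O(UVB^{-1/2}+U)$ choices for $(b,c)$, and there are $O(UV)$ choices for $(p,q)$. The contribution of these pairs is therefore
\[
 \ll B^{-1/2}\frac{UV}T+T^{-1/2}.
\]

For an inequivalent pair we put $\mu=T^\eps\sqrt{\kappa/T}$, which is at most one, and insert the factor $\chi(\dot\Delta/\mu)$. The omitted part is negligible by \eqref{eq:parts} with $R=T\mu$ and $Y=\kappa/\mu$, since $Y/R=T^{-2\eps}$. The new cutoff does not depend on $t$. We may therefore integrate in $t$ first and use \eqref{eq:W}. Apart from an error $O_B(T^{-N})$, the pair contributes $O((TUV)^{-1})$ times the measure of the set of $s$ for which
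\[
 \gamma,\gamma'\in\cC(U,V;s),\qquad|\Delta(s)|\le T^\eps/H,\qquad|\dot\Delta(s)|\le7\mu.
\]
At such a point, \eqref{eq:PQ} and the mean value theorem give
\[
 Q^2-Q'^2\ll UV|\Delta|,\qquad PQ-P'Q'\ll U^2|\Delta|.
\]
Since $2v_+v_-=PQ\dot r_\gamma$ and $|\dot r_{\gamma'}|\le2$, it follows that
\[
 v_+v_--v_+'v_-'\ll UV|\dot\Delta|+U^2|\Delta|\lesssim U\Bigl(\frac{UV}T\Bigr)^{1/2}+\frac{U^2}H\ll U.
\]
Thus \eqref{eq:conditions} holds. We apply Lemma~\ref{lem:pairs} for each $s$ and integrate. The inequivalent pairs contribute $\lesssim T^{-\delta}$ to \eqref{eq:opened}, and the proposition follows on taking $\eps$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moment}]
The scalar term $S_n^0$ equals $2/\sqrt n$ if $n$ is a square, and vanishes otherwise. It does not depend on $s$ or $t$, so
\[
 \|S^0\|_\Xi^2\ll\int_\Xi\bigl|\widehat{\psi^2}(\xi)\bigr|^2\,d\xi\ll1/B.
\]
There are $O(\log^2T)$ other pieces in \eqref{eq:decomposition}, and $\sum_{U,V}(UV/T)^{1/2}\ll1$. The triangle inequality, Lemma~\ref{lem:near} and Proposition~\ref{prop:far} give
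\[
 \|S\|_\Xi\ll B^{-1/4}+O_B(T^{-\delta/4}\log^2T).
\]
We insert this in Proposition~\ref{prop:reduction}. The choice $\Xi=\RR$, $B=1$ gives \eqref{eq:moment} by Plancherel's theorem, and the other choice gives \eqref{eq:variance}.
\end{proof}

\end{document}
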